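\documentclass[12pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage[margin=2cm]{geometry}
\usepackage{mathtools,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem*{notation}{Notation}
\theoremstyle{plain}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{pro}[defi]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ceq}{\coloneqq}
\newcommand{\hau}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\loc}{{\operatorname{loc}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}

\title[Euclidean regularity of minimizers in CC spaces of step two]{Euclidean regularity of perimeter minimizers in Carnot-Carath\'eodory spaces of step two}
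\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every Carnot-Carath\'eodory space of step two, the characteristic function of a perimeter minimizer has bounded Euclidean variation up to one logarithm. For minimizers in contact manifolds, and for the isoperimetric sets of every Carnot group of step two, we remove the logarithm: these sets have locally finite Euclidean perimeter and solve the mean curvature equation. No a priori regularity is assumed. The estimates fail in step three.
\end{abstract}

\maketitle

\section{Introduction}

The classical theory of minimal boundaries starts from De Giorgi's theorem, by which a set of finite perimeter in $\R^n$ has a rectifiable reduced boundary. Intrinsic versions of this theorem are now known in Carnot-Carath\'eodory (CC) spaces, where the perimeter only measures derivatives along a family $X=(X_1,\dots,X_m)$ of H\"ormander vector fields. Franchi, Serapioni and Serra Cassano \cite{fssc01,fssc03} treated Carnot groups of step two, and Verzellesi \cite{verz} recently treated all Carnot groups. Di Marco \cite{dm} proved that, in equiregular CC spaces, the jump set of any locally integrable function is intrinsically rectifiable.

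These theorems cover a boundary, or a jump set, by $C^1_X$-hypersurfaces, that is, by level sets of functions with continuous nonvanishing horizontal gradient. Such hypersurfaces can be fractal: Kirchheim and Serra Cassano \cite{ksc} built one of Euclidean dimension $5/2$ in the three-dimensional Heisenberg group. This is a basic obstacle for variational problems. A smooth deformation of a set of finite $X$-perimeter may have infinite $X$-perimeter, so it is not even clear that a minimizer solves the minimal surface equation; see \cite{montinotes} for a discussion.

The purpose of this paper is to show that, in step two, minimality rules out this fractal behaviour. Let $X_1,\dots,X_m$ be smooth vector fields on an open set $\Omega\subset\R^n$, $n\ge2$. We say that $X$ has \emph{step two} if the vectors $X_i(x)$ and $[X_i,X_j](x)$ span $\R^n$ at every $x\in\Omega$. We assume neither linear independence nor equiregularity. Given a bounded Lipschitz function $g$, a set $E$ of locally finite $X$-perimeter (Definition \ref{def_per}) is a \emph{$g$-minimizer} if
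\[
P_X(E,A)+\int_{E\cap A}g\,dx\le P_X(F,A)+\int_{F\cap A}g\,dx
\]
whenever $A\Subset\Omega$ is open and $E\triangle F\Subset A$. Perimeter minimizers correspond to $g=0$. Unless stated otherwise, Lipschitz functions, balls and Hausdorff measures are the Euclidean ones.

Most regularity theorems for minimizers concern Heisenberg groups and start from a graph, usually assumed Lipschitz or $C^1$; see for instance \cite{ccm09,ccm10,chy09,scv}. Without such assumptions there are density estimates and Ahlfors regularity \cite{lr} and, in Heisenberg groups, an intrinsic Lipschitz approximation and a height estimate \cite{monti14,mv}. As for Euclidean regularity, a set of finite $X$-perimeter has half a derivative in $L^1$. Our first result shows that a minimizer has a full derivative, up to a logarithm.

\begin{teo}\label{teo_main}
Let $X$ have step two and let $E$ be a $g$-minimizer in $\Omega$. For every compact set $K\subset\Omega$ there are $C,h_0>0$, depending only on $X$, $\Omega$, $K$ and $\|g\|_{W^{1,\infty}}$, such that
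\begin{equation}\label{eq_main}
\int_K|\chi_E(x+h)-\chi_E(x)|\,dx\le C|h|\log\frac1{|h|}\qquad\text{for every }h\in\R^n,\ 0<|h|<h_0 .
\end{equation}
In particular $\chi_E\in W^{s,1}_\loc(\Omega)$ for every $s<1$. Moreover, the measure $P_X(E,\cdot)$ is concentrated on a set of Euclidean Hausdorff dimension at most $n-1$.
\end{teo}

In the most studied situations we can remove the logarithm. If $E$ has locally finite Euclidean perimeter, we write $\partial^*E$ for its Euclidean reduced boundary, $N$ for its outer unit normal, and $N_X\ceq(\langle N,X_i\rangle)_{i=1}^m$. The points where $N_X=0$ are called \emph{characteristic}.

\begin{teo}\label{teo_bv}
Let $X$ have step two, and assume one of the following.
\begin{itemize}
\item[(a)] $E$ is a $g$-minimizer, $n=3$ and $m=2$.
\item[(b)] $E$ is a $g$-minimizer, and the matrix $(\langle\xi,[X_i,X_j](x)\rangle)_{ij}$ has rank at least four whenever $x\in\Omega$ and $\xi\ne0$ is orthogonal to $X_1(x),\dots,X_m(x)$.
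\item[(c)] $E$ is an isoperimetric set in a Carnot group of step two and homogeneous dimension $Q$. In this case set $g\equiv-(1-1/Q)P_X(E)/|E|$.
\end{itemize}
Then $E$ has locally finite Euclidean perimeter, its characteristic set is $\hau^{n-1}$-negligible, and
\begin{equation}\label{eq_char}
\int_{K\cap\partial^*E}|N_X|^{-\gamma}\,d\hau^{n-1}<\infty\qquad\text{for every compact $K\subset\Omega$ and every }0<\gamma<1 .
\end{equation}
In case \textup{(b)} one may take $\gamma=1$. Finally, for every vector field $V\in C^\infty_c(\Omega,\R^n)$,
\begin{equation}\label{eq_first}
\int_{\partial^*E}\Big(\sum_{i=1}^m\frac{\langle N,X_i\rangle}{|N_X|}\langle N,[V,X_i]\rangle+|N_X|\dv V+g\langle N,V\rangle\Big)d\hau^{n-1}=0 .
\end{equation}
\end{teo}

The statements on $g$-minimizers are local, and a smooth positive density can be absorbed into $X$ and $g$. They therefore hold on sub-Riemannian manifolds. Cases (a) and (b) together cover \emph{all contact manifolds}, including the Heisenberg groups and the rototranslation group. In the equiregular setting, $P_X(E,\cdot)$ controls the $(Q-1)$-dimensional CC Hausdorff measure on the intrinsic jump set of $\chi_E$ \cite{amb02}. Hence, for the sets of Theorem \ref{teo_bv}, the hypersurfaces in \cite{dm} can be chosen of class $C^1$ in the Euclidean sense.

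The exponent in \eqref{eq_char} is optimal in case (a). Indeed, for $X_1=\partial_x$ and $X_2=\partial_y+x\partial_t$, the set $\{t<0\}$ is calibrated by $\operatorname{sgn}(x)X_2$, and $|N_X|=|x|$. The assumption on the step is optimal too: in the Engel group the right-hand side of \eqref{eq_main} cannot be replaced by anything smaller than $|h|^{1/2}$ (Proposition \ref{pro_engel}). We do not know whether the logarithm in \eqref{eq_main} can always be removed, and we do not prove that minimizers are smooth.

Let us describe the proof. We add the fields $\ve\partial_1,\dots,\ve\partial_n$ to $X$ and approximate $E$, with a polynomial rate in $\ve$, by minimizers of the resulting Riemannian perimeter $\sigma$ (Proposition \ref{pro_approx}). Their Euclidean area is $\int\rho\,d\sigma$ for a density $\rho\le1/\ve$, which we have to bound. To this end we test the stability inequality with a localized version of $\sqrt{\rho^2+\Lambda^2}$, where $\Lambda$ is a large parameter. The terms of the second variation that have no sign and are not bounded uniformly in $\ve$ then combine into a perfect square. Optimizing in $\Lambda$ bounds a curvature energy by $(\int\rho^2d\sigma)^{1/2}$. In the other direction, a Hardy inequality bounds $\int\rho^2d\sigma$ by $\log^2(1/\ve)$ times the same energy; this is where the step enters. The square root allows us to close the estimate.

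Several ingredients have antecedents. Riemannian approximation is used in \cite{ccm09,ccm10}, and in the recent work \cite{ckl} on the isoperimetric problem in Heisenberg groups, which also involves variations along the centre. Singling out a given minimizer by penalization is the selection principle of \cite{cl}. Sub-Riemannian second variation formulas can be found in \cite{dgn,hrr}. Deriving integral estimates from stability goes back to \cite{ssy}, and $\Lambda$ plays the role of the free parameter in the curvature-dimension inequality of Baudoin and Garofalo \cite{bg}. For groups, condition (b) is related to the hypergenerated groups of \cite{lnpv}.

Section \ref{sec_prel} contains the preliminaries and the approximation. The estimates for Riemannian minimizers are proved in Section \ref{sec_est}. We deduce Theorems \ref{teo_main} and \ref{teo_bv} in Section \ref{sec_main}, and give the example of step three in Section \ref{sec_engel}.

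\section{Notation and preliminary results}\label{sec_prel}

\begin{defi}\label{def_per}
For $v\in L^1_\loc(\Omega)$ and an open set $A\subset\Omega$ let
\[
|Xv|(A)\ceq\sup\Big\{\int v\dv\Big(\sum_i\vp_iX_i\Big)dx:\ \vp\in C^1_c(A,\R^m),\ |\vp|\le1\Big\}.
\]
If this is finite for all $A\Subset\Omega$, it is the total variation of the vector measure $Xv$. The \emph{$X$-perimeter} of $E$ is $P_X(E,\cdot)\ceq|X\chi_E|$.
\end{defi}

We use freely the lower semicontinuity of $|Xv|$, the Leibniz rule for Lipschitz factors and the coarea formula \cite{fssc96,gn96}. Suppose that $E$ has locally finite Euclidean perimeter, and let $\Phi_t$ be the flow of a smooth field $V$ with compact support in $A$. Then
\begin{equation}\label{eq_flow}
P_X(\Phi_t(E),A)=\int_{A\cap\partial^*E}\big|(\langle N,\Phi_t^*X_i\rangle)_i\big|\det D\Phi_t\,d\hau^{n-1},
\end{equation}
where $\Phi_t^*X_i\ceq(D\Phi_t)^{-1}X_i\circ\Phi_t$ satisfies $\frac d{dt}\Phi_t^*X_i=\Phi_t^*[V,X_i]$. Moreover, $P_X(E,\cdot)$ is the restriction of $|N_X|\hau^{n-1}$ to $\partial^*E$.

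We also recall a standard iteration lemma \cite[Lemma 6.1]{giusti}.

\begin{lem}\label{lem_iter}
Let $M:[1,2]\to[0,\infty)$ be bounded, and assume that $M(r)\le\frac12M(R)+A(R-r)^{-k}$ whenever $1\le r<R\le2$. Then $M(3/2)\le C_kA$.
\end{lem}

\begin{notation}
We write $B_r$ for the ball of radius $r$ centred at $0$, and $|E|$ for Lebesgue measure. After a translation and a Euclidean rescaling, we may assume in local statements that $\overline{B_5}\subset\Omega$. For $0<\ve<1/3$ we set
\[
Y=(Y_1,\dots,Y_{m+n})\ceq(X_1,\dots,X_m,\ve\partial_1,\dots,\ve\partial_n),
\]
and define $|Yv|$ and $P_Y$ as above. \emph{Constants denoted by $C$ or $c$, or implied by $O(\cdot)$, never depend on $\ve$.}
\end{notation}

In the rest of this section $E$ is a $g$-minimizer, $\chi\ceq\chi_E$, and $\chi^\tau\ceq\chi*\phi_\tau$, where $\phi_\tau$ is a standard even mollifier supported in $B_\tau$. Let $\eta(x)\ceq\min\{1,(3-|x|)_+\}$. For measurable $v:B_3\to[0,1]$ we define
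\[
\cF_\ve(v)\ceq\int_{B_3}\eta\,d|Yv|+\int_{B_3}\big(\eta gv+|X\eta|\,|v-\chi|\big)dx ,
\]
and we define $\cF_0$ in the same way with $X$ in place of $Y$.

\begin{lem}\label{lem_moll}
We have $P_X(E,B_4)\le C$, and $\cF_0(\chi)\le\cF_0(v)\le\cF_\ve(v)$ for every $v$. For $0<\tau<1$,
\begin{equation}\label{eq_moll}
\int_{B_3}\big(|\chi^\tau-\chi|+\tau|D\chi^\tau|+|X\chi^\tau-(X\chi)*\phi_\tau|\big)dx\le C\tau^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $0\le\vp\le1$ be Lipschitz with compact support in $\Omega$, and let $0\le v\le1$. Compare $E$ with the superlevel sets of $\vp v+(1-\vp)\chi$. The coarea formula and the Leibniz rule give
\[
\int\vp\,d|X\chi|\le\int\vp\,d|Xv|+\int\big(|X\vp|\,|v-\chi|+\vp g(v-\chi)\big)dx .
\]
Taking $v=0$ gives the first claim. Taking $\vp=(\eta-1/j)_+$ and letting $j\to\infty$ gives the second.

Next we recall why
\begin{equation}\label{eq_half}
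\int_{B_3}|\chi(x+h)-\chi(x)|\,dx\le C|h|^{1/2}\qquad\text{for }|h|\le1 .
\end{equation}
We may assume $h$ small. By \cite{nsw}, Lebesgue measure is locally doubling on CC balls, and the CC distance between $x$ and $x+h$ is at most $r\ceq C|h|^{1/2}$. Let $D(x)$ be the average of $|\chi-\chi(x)|$ on the CC ball of centre $x$ and radius $2r$. Then the integrand in \eqref{eq_half} is at most $C(D(x)+D(x+h))$. The $L^1$ Poincar\'e inequality on CC balls \cite{jerison,gn96}, summed over a covering with bounded overlap, gives $\int_{B_{7/2}}D\,dx\le CrP_X(E,B_4)$. This proves \eqref{eq_half}.

The first two terms in \eqref{eq_moll} are bounded directly by \eqref{eq_half}. For the third, we write
\[
\big(X_i\chi^\tau-(X_i\chi)*\phi_\tau\big)(x)=\int(\chi(y)-\chi(x))\dv_y\big(\phi_\tau(x-y)(X_i(y)-X_i(x))\big)dy .
\]
The kernel is $O(\tau^{-n})$ and is supported in $\{|x-y|\le\tau\}$, so \eqref{eq_half} applies again.
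\end{proof}

\begin{pro}\label{pro_approx}
For every $\ve$ there are a smooth function $g_\ve$ and a set $E_\ve$, which is a $g_\ve$-minimizer for the fields $Y$ in $B_2$, such that
\[
\|g_\ve\|_{C^1(B_2)}+P_Y(E_\ve,B_2)\le C,\qquad|(E_\ve\triangle E)\cap B_2|\le C\ve^{1/6}.
\]
As $\ve\to0$, the measures $P_Y(E_\ve,\cdot)$ converge weakly to $P_X(E,\cdot)$ in $B_2$.
\end{pro}

\begin{proof}
Set $t\ceq\ve^{1/3}$ and $g_\ve\ceq g*\phi_\ve+t(1-2\chi^t)$, which is bounded in $C^1$. For $0\le v\le1$ we have $|v-\chi|=(1-2\chi)(v-\chi)$. Hence, by \eqref{eq_moll},
\[
\cG(v)\ceq\cF_\ve(v)+\int\eta(g_\ve-g)(v-\chi)\,dx=\cF_\ve(v)+t\int\eta|v-\chi|\,dx+O(\ve^{1/2}).
\]
Since $|Yv|\ge\ve|Dv|$, the functional $\cG$ has a minimizer. Its lower order terms are affine in $v$, so by the coarea formula some characteristic function $\chi_{E_\ve}$ is a minimizer. As $\eta=1$ on $B_2$, the set $E_\ve$ is a $g_\ve$-minimizer there.

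Since $|Y\chi^\ve|\le|X\chi^\ve|+\ve|D\chi^\ve|$ and $|\eta*\phi_\ve-\eta|\le\ve$, estimate \eqref{eq_moll} gives $\cG(\chi^\ve)\le\cF_0(\chi)+C\ve^{1/2}$. Therefore
\[
\cF_\ve(\chi_{E_\ve})+t\int_{E_\ve\triangle E}\eta\,dx\le\cF_0(\chi)+C\ve^{1/2}.
\]
This bounds $P_Y(E_\ve,B_2)$. Since $\cF_\ve(\chi_{E_\ve})\ge\cF_0(\chi)$, it also gives $\int_{E_\ve\triangle E}\eta\,dx\le C\ve^{1/6}$. Finally, it yields $\limsup_{\ve\to0}\int\eta\,d|Y\chi_{E_\ve}|\le\int\eta\,d|X\chi|$. Together with lower semicontinuity on open sets, this implies the weak convergence.
\end{proof}

\section{Uniform estimates for Riemannian minimizers}\label{sec_est}

In this section $F$ is a set which minimizes
\begin{equation}\label{eq_funct}
P_Y(F,B_2)+\int_{F\cap B_2}g_0\,dx+\beta\big(|F\cap B_2|-v_0\big)^2
\end{equation}
under perturbations with compact support in $B_2$. Here $g_0$ is smooth and $\beta\ge0$; the case $\beta>0$ is needed only for isoperimetric sets. We set $g\ceq g_0+2\beta(|F\cap B_2|-v_0)$. Constants may depend on $X$, on $\beta$, and on upper bounds for $\|g\|_{C^1(B_2)}$ and $P_Y(F,B_2)$. Repeated indices $a,b,c$ are summed from $1$ to $m+n$.

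The functional $P_Y$ is the perimeter of a smooth Riemannian metric, conformal to the one with cometric $Y_a\otimes Y_a$. Hence the classical regularity theory applies; see \cite[Part III]{maggi} and \cite{morgan}. The boundary of $F$ in $B_2$ is the union of a smooth hypersurface $S$ and a relatively closed set $\Sigma$ of dimension at most $n-8$, which is empty if $n\le7$. Moreover, locally $\hau^{n-1}(S\cap B(x,r))\le C_\ve r^{n-1}$.

Near $S$, let $u$ be the signed distance from $S$ for the cometric $Y_a\otimes Y_a$, negative in $F$. Thus $|Yu|=1$. We set
\[
\xi\ceq Du,\qquad\rho\ceq|\xi|,\qquad\xi(V)\ceq Vu,\qquad\nu_a\ceq\xi(Y_a),\qquad\omega_{ab}\ceq\xi([Y_a,Y_b]),\qquad\kappa_b\ceq\nu_a\omega_{ab}.
\]
Then $|\nu|=1$, $c\le\rho\le1/\ve$ and $|\omega|+|\kappa|\le C\rho$. The measure $\sigma\ceq P_Y(F,\cdot)$ satisfies
\[
\hau^{n-1}=\rho\,\sigma\qquad\text{on }S .
\]
In this section, integrals with no specified measure are taken on $S$ with respect to $\sigma$.

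Let $Y_\nu\ceq\nu_aY_a$ and $\nabla_a\ceq Y_a-\nu_aY_\nu$. The fields $\nabla_a$ are tangent to the level sets of $u$, and $\nu_a\nabla_a=0$. For a vector-valued function $p=(p_a)$ and a function $\zeta$ we define
\[
\Div p\ceq\dv(p_a\nabla_a),\qquad\Delta\zeta\ceq\Div\nabla\zeta .
\]
By the coarea formula, $\Div p$ restricts on $S$ to the divergence of the tangent field $p_a\nabla_a$ with respect to $\sigma$. The mean curvature is $H\ceq\dv Y_\nu$, and the Euler-Lagrange equation is $H+g=0$ on $S$. Finally, we set
\[
q\ceq-Y_\nu(H+g),\qquad\cL\ceq\Delta+q,\qquad\cQ(\zeta)\ceq\int\big(|\nabla\zeta|^2-q\zeta^2\big).
\]

\begin{lem}\label{lem_jacobi}
Let $V$ be a smooth vector field, $V_a\ceq[Y_a,V]$ and $\vartheta_a\ceq\dv Y_a$. On $S$ we have
\begin{align}
\label{eq_div}\Div p&=\nabla_ap_a-\kappa\cdot p+O(|p|),\\
\label{eq_skew}\nabla_a\nu_b-\nabla_b\nu_a&=\omega_{ab}-\nu_a\kappa_b+\kappa_a\nu_b,\\
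\label{eq_jac}\cL\,\xi(V)&=2\nabla_a\xi(V_a)-\kappa_a\xi(V_a)-Vg+R_V,\\
\label{eq_q}q&=|\nabla\nu|^2+2\nu_b\nabla_a\omega_{ab}+|\kappa|^2+O(\rho),
\end{align}
where $R_V\ceq(\nu_a\nu_b-\delta_{ab})\xi([Y_b,V_a])+(\vartheta_a+g\nu_a)\xi(V_a)-\nu_aV\vartheta_a$. If $V$ has compact support in $B_2\setminus\Sigma$ and flow $\Phi_t$, then
\begin{equation}\label{eq_second}
\frac{d^2}{dt^2}\Big|_{t=0}\Big(P_Y(\Phi_t(F),B_2)+\int_{\Phi_t(F)\cap B_2}g\,dx\Big)=\cQ(\xi(V)).
\end{equation}
\end{lem}

\begin{proof}
Differentiating $|Yu|^2=1$ along $V$ gives $\nu_aVY_au=0$. Hence
\begin{equation}\label{eq_eik}
Y_\nu\xi(V)=\nu_a\xi(V_a),\qquad\text{and in particular}\qquad Y_\nu\nu_b=\kappa_b .
\end{equation}
It follows that $\dv\nabla_a=\vartheta_a-\kappa_a-\nu_aH$ and $\nabla_a\nu_b=Y_aY_bu-\nu_a\kappa_b$. These give \eqref{eq_div} and \eqref{eq_skew}.

Let $\Delta_Y\ceq Y_aY_a+\vartheta_aY_a$. Then $H=\Delta_Yu$ and $\Delta=\Delta_Y-Y_\nu Y_\nu-HY_\nu$. Commuting $\Delta_Y$ with $V$, we find
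\[
\Delta_Y\xi(V)=VH+2Y_a\xi(V_a)-\xi([Y_a,V_a])+\vartheta_a\xi(V_a)-\nu_aV\vartheta_a .
\]
By \eqref{eq_eik},
\[
Y_a\xi(V_a)=\nabla_a\xi(V_a)+\nu_a\nu_b\xi([Y_b,V_a]),\qquad Y_\nu Y_\nu\xi(V)=\kappa_a\xi(V_a)+\nu_a\nu_b\xi([Y_b,V_a]).
\]
The field $V-\xi(V)Y_\nu$ is tangent to $S$, so $V(H+g)=-q\,\xi(V)$ on $S$. Collecting these formulas proves \eqref{eq_jac}.

For $V=Y_b$, formula \eqref{eq_jac} reads $\cL\nu_b=2\nabla_a\omega_{ab}-\kappa_a\omega_{ab}+O(\rho)$. We multiply by $\nu_b$ and use $\nu_b\Delta\nu_b=-|\nabla\nu|^2$ and $\omega_{ab}\nu_b=-\kappa_a$. This gives \eqref{eq_q}.

Finally, let $u_t\ceq u\circ\Phi_{-t}$ and $H_t\ceq\dv(|Yu_t|^{-1}(Y_au_t)Y_a)$. The first derivative of the functional in \eqref{eq_second} is $\int_{\Phi_t(S)}(H_t+g)\langle N,V\rangle\,d\hau^{n-1}$. At $t=0$ the function $(H_t+g)\circ\Phi_t$ vanishes on $S$, and its derivative is $-\Delta\xi(V)+V(H+g)=-\cL\xi(V)$. This proves \eqref{eq_second}.
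\end{proof}

By \eqref{eq_second} and minimality,
\begin{equation}\label{eq_stab}
\cQ(\zeta)\ge-2\beta\Big(\int\zeta\Big)^2
\end{equation}
for every Lipschitz function $\zeta$ with compact support in $S$. The next lemma allows us to ignore the singular set. Let $\cT$ be the space of bounded, locally Lipschitz functions $\zeta$ on $S$ which vanish outside a compact subset of $B_2$ and satisfy $\nabla\zeta\in L^2(\sigma)$.

\begin{lem}\label{lem_sing}
The functions $|\nabla\nu|^2$, $|\nabla\xi|^2$ and $q$ are $\sigma$-integrable on compact subsets of $B_2$, and \eqref{eq_stab} holds for all $\zeta\in\cT$. If $p\in L^2(\sigma)$ is locally Lipschitz on $S$, vanishes outside a compact subset of $B_2$ and satisfies $\Div p\in L^1(\sigma)$, then $\int\Div p=0$. For $\vp\in C^\infty_c(B_2)$ and $w=\xi(V)$ with $V$ smooth,
\begin{equation}\label{eq_ground}
\cQ(\vp w)=\int\big(w^2|\nabla\vp|^2-\vp^2w\cL w\big).
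\end{equation}
\end{lem}

\begin{proof}
Fix a compact set $K\subset B_2$. The bounds on the dimension of $\Sigma$ and on the area of $S$ give the usual Lipschitz cut-offs $0\le\eta_j\le1$: they vanish near $\Sigma\cap K$, tend to $1$ $\sigma$-a.e., and satisfy $\int_K|\nabla\eta_j|^2\to0$.

Since $\ve\xi=(\nu_{m+1},\dots,\nu_{m+n})$, we have $|\nabla\xi|\le|\nabla\nu|/\ve$. Thus \eqref{eq_q} gives $\big|q-|\nabla\nu|^2\big|\le C_\ve(1+|\nabla\nu|)$. We test \eqref{eq_stab} with $\vp\eta_j$, where $\vp$ is smooth and supported in $K$. Fatou's lemma then proves the integrability. The next two claims follow by considering $\eta_j\zeta$ and $\eta_jp$ and letting $j\to\infty$. For \eqref{eq_ground}, take $p=\vp^2w\nabla w$, whose divergence is integrable by \eqref{eq_jac}.
\end{proof}

We now fix smooth vector fields $Z_1,\dots,Z_l$, independent of $\ve$, which together with $X$ span $\R^n$ at every point of $\overline{B_2}$. Constants may also depend on them. We set
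\[
\alpha\ceq(\xi(Z_1),\dots,\xi(Z_l)),\qquad\text{so that}\qquad c\rho\le1+|\alpha|\le C\rho .
\]
The first identity of the next lemma is the perfect square mentioned in the Introduction.

\begin{lem}\label{lem_square}
At every point of $S$, and for every $v\in\R^{m+n}$,
\begin{align}
\label{eq_square}q+|v|^2&=|\nabla\nu|^2+|v-\kappa|^2+O(e(v)),\\
\label{eq_divk}\Div\kappa&=\kappa\cdot(v-\kappa)+O(|\nabla\nu|^2+e(v)),
\end{align}
where $e(v)\ceq|\nabla\alpha-\alpha\otimes v|+|v-\kappa|+|\nabla\nu|+\rho$. Moreover,
\begin{equation}\label{eq_horm}
\rho\le C(1+|\kappa|+|\nabla\nu|).
\end{equation}
\end{lem}

\begin{proof}
Write $[Y_a,Y_b]=\sum_kc^k_{ab}Z_k+\sum_id^i_{ab}X_i$, with coefficients bounded in $C^1$ uniformly in $\ve$. Then $\omega_{ab}=\sum_kc^k_{ab}\alpha_k+\sum_id^i_{ab}\nu_i$. Since $|v|\le|v-\kappa|+C\rho$, we obtain
\begin{equation}\label{eq_domega}
\nabla_c\omega_{ab}=\sum_kc^k_{ab}\nabla_c\alpha_k+O(|\nabla\nu|+\rho)=v_c\omega_{ab}+O(e(v)).
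\end{equation}
Hence $\nu_b\nabla_a\omega_{ab}=-\kappa\cdot v+O(e(v))$, and \eqref{eq_square} follows from \eqref{eq_q}.

By \eqref{eq_div} and \eqref{eq_domega},
\[
\Div\kappa=\omega_{ab}\nabla_b\nu_a+\kappa\cdot v-|\kappa|^2+O(e(v)).
\]
We have $\nu_a\nabla_b\nu_a=0$ and $\nu_b\nabla_b\nu_a=0$. So \eqref{eq_skew} gives $\omega_{ab}\nabla_b\nu_a=(\nabla_a\nu_b-\nabla_b\nu_a)\nabla_b\nu_a$, which is $O(|\nabla\nu|^2)$. This proves \eqref{eq_divk}.

Finally, $\rho\le C(1+|\omega|)$ because $X$ has step two, and $|\omega|\le2|\nabla\nu|+2|\kappa|$ by \eqref{eq_skew}.
\end{proof}

The following is the key estimate. It controls curvature and $\rho$ in terms of the cost of moving $S$ along the fields $Z_k$.

\begin{pro}\label{pro_key}
Let $\Lambda\ge1$, $0<\delta\le1$, and $\psi\in C^\infty_c(B_2)$ with $0\le\psi\le1$. Let $f=(f_1,\dots,f_l)\in\cT^l$ be equal to $\alpha$ on $S\cap\{\psi>0\}$, and set $\zeta\ceq\sqrt{|f|^2+\Lambda^2\psi^2}$. If $J\ge0$ and $\sum_k\cQ(f_k)-\cQ(\zeta)\le J$, then
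\begin{equation}\label{eq_key}
\int\psi^2\Big(|\nabla\nu|^2+\frac{\delta^2\rho^2}{(1+\rho/\Lambda)^\delta}\Big)\le\frac{CJ}{\Lambda^2}+C\int(\psi^2+|\nabla\psi|^2)(\Lambda^2+\rho).
\end{equation}
The constant does not depend on $\Lambda$, $\delta$, $\psi$ or $f$.
\end{pro}

\begin{proof}
Define
\[
\cE(v)\ceq|\nabla\nu|^2+|v-\kappa|^2+\Lambda^{-2}|\nabla\alpha-\alpha\otimes v|^2,\qquad\cE\ceq\min_v\cE(v),
\]
and note that $e(v)\le3\Lambda\sqrt{\cE(v)}+\rho$.

\emph{Step 1: An upper bound for $\cE$.}\\
We have $\zeta\in\cT$ and
\[
\sum_k\cQ(f_k)-\cQ(\zeta)=\int G,\qquad G\ceq|\nabla f|^2-|\nabla\zeta|^2+\Lambda^2\psi^2q .
\]
On $\{\psi=0\}$ we have $\zeta=|f|$, so $G\ge0$ almost everywhere there. On $\{\psi>0\}$ take $v\ceq\nabla\zeta/\zeta$. Since $\zeta^2v=\sum_k\alpha_k\nabla\alpha_k+\Lambda^2\psi\nabla\psi$, we have
\[
|\nabla\alpha-\alpha\otimes v|^2+\Lambda^2|\nabla\psi-\psi v|^2=|\nabla\alpha|^2+\Lambda^2|\nabla\psi|^2-|\nabla\zeta|^2 .
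\]
Using \eqref{eq_square} and $\psi\le1$, we deduce
\begin{align*}
\Lambda^{-2}G&=\Lambda^{-2}|\nabla\alpha-\alpha\otimes v|^2+\psi^2(q+|v|^2)-2\psi\nabla\psi\cdot v\\
&\ge\psi^2\cE(v)-C\psi^2\big(\Lambda\sqrt{\cE(v)}+\rho\big)-C\psi|\nabla\psi|\big(\sqrt{\cE(v)}+\rho\big)\\
&\ge\tfrac12\psi^2\cE(v)-C(\psi^2+|\nabla\psi|^2)(\Lambda^2+\rho).
\end{align*}
Therefore
\begin{equation}\label{eq_energy}
\int\psi^2\cE\le2\Lambda^{-2}J+C\int(\psi^2+|\nabla\psi|^2)(\Lambda^2+\rho).
\end{equation}

\emph{Step 2: A Hardy inequality.}\\
Now let $v$ be the vector for which $\cE(v)=\cE$. Set $\Psi\ceq\sqrt{|\alpha|^2+\Lambda^2}$ and $w\ceq(\Lambda/\Psi)^\delta$. Since $\Lambda\le\Psi$ and $|\kappa|\le C\Psi$,
\[
\nabla\log\Psi=\frac{|\alpha|^2}{\Psi^2}\,v+O\Big(\frac{|\nabla\alpha-\alpha\otimes v|}{\Psi}\Big)=\kappa-\frac{\Lambda^2}{\Psi^2}\kappa+O(\sqrt\cE)=\kappa+O(\sqrt\cE+\Lambda).
\]
By \eqref{eq_divk} and \eqref{eq_horm},
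\[
|\Div\kappa|\le C|\kappa|(\sqrt\cE+\Lambda)+C(\cE+\Lambda^2).
\]
Lemma \ref{lem_sing} gives $\int\Div(\psi^2w\kappa)=0$, and $\nabla w=-\delta w\nabla\log\Psi$. Hence
\[
\delta\int\psi^2w|\kappa|^2\le C\int\psi w|\kappa|\big(\psi(\sqrt\cE+\Lambda)+|\nabla\psi|\big)+C\int\psi^2w(\cE+\Lambda^2).
\]
The left-hand side is finite, because $|\kappa|\le C/\ve$. By Young's inequality, $w\le1$ and \eqref{eq_horm}, we get
\[
\delta^2\int\psi^2w\rho^2\le C\int\big(\psi^2(\cE+\Lambda^2)+|\nabla\psi|^2\big).
\]
Since $w\ge c(1+\rho/\Lambda)^{-\delta}$ and $|\nabla\nu|^2\le\cE$, this and \eqref{eq_energy} prove \eqref{eq_key}.
\end{proof}

We will pass from \eqref{eq_key} with $\delta=1$ to the Euclidean area through the elementary inequality
\begin{equation}\label{eq_elem}
\Lambda\rho\le\Lambda^2+\frac{2\rho^2}{1+\rho/\Lambda}.
\end{equation}
It remains to estimate the cost $J$. Euclidean translations are not symmetries of $X$, and \eqref{eq_jac} produces terms of size $\rho^3$. These terms turn out to form a divergence.

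\begin{lem}\label{lem_cost}
If $\beta=0$, then for every $\vp\in C^\infty_c(B_2)$
\[
\sum_{k=1}^n\cQ(\vp\xi_k)\le C\int(\vp^2+|\nabla\vp|^2)\rho^2 .
\]
\end{lem}

\begin{proof}
Let $J$ denote the left-hand side, and write $\xi=\rho\lambda$ with $|\lambda|=1$. By \eqref{eq_stab},
\begin{equation}\label{eq_lambda}
\int\vp^2\rho^2|\nabla\lambda|^2=J-\cQ(\vp\rho)\le J .
\end{equation}
We have $\xi([Y_a,\partial_k])=(\Gamma_a\xi)_k$ for matrices $\Gamma_a(x)$ bounded in $C^1$. Thus \eqref{eq_jac} gives
\[
\cL\xi=2\Gamma_a\nabla_a\xi-\kappa_a\Gamma_a\xi+O(\rho).
\]
Set $p_a\ceq\langle\lambda,\Gamma_a\lambda\rangle$, so that $|p|\le C$ and $|\nabla p|\le C(1+|\nabla\lambda|)$. By \eqref{eq_div},
\[
\langle\xi,\cL\xi\rangle=p\cdot\nabla\rho^2-\rho^2\kappa\cdot p+O\big(\rho^2(1+|\nabla\lambda|)\big)=\Div(\rho^2p)+O\big(\rho^2(1+|\nabla\lambda|)\big).
\]
We insert this in \eqref{eq_ground} and integrate by parts. Young's inequality gives
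\[
J\le C\int(\vp^2+|\nabla\vp|^2)\rho^2+\frac12\int\vp^2\rho^2|\nabla\lambda|^2 ,
\]
and we conclude by \eqref{eq_lambda}.
\end{proof}

\begin{teo}\label{teo_unif}
Assume $\beta=0$. Then
\begin{equation}\label{eq_log}
\hau^{n-1}(S\cap B_1)=\int_{B_1}\rho\le C\log(1/\ve).
\end{equation}
If $X$ is as in Theorem \textup{\ref{teo_bv}(b)}, then $\int_{B_1}\rho^2\le C$. If $n=3$ and $m=2$, then $\int_{B_1}\rho^{2-\delta}\le C\delta^{-2}$ for every $0<\delta\le1$.
\end{teo}

\begin{proof}
Given $1\le r<R\le2$, choose $\psi\in C^\infty_c(B_{(r+R)/2})$ equal to $1$ on $B_r$, and $\vp\in C^\infty_c(B_R)$ equal to $1$ on $B_{(r+R)/2}$. We take both with values in $[0,1]$ and with derivatives of order $j\le3$ bounded by $C(R-r)^{-j}$. Since $\beta=0$, in Proposition \ref{pro_key} we have $\cQ(\zeta)\ge0$.

\emph{Step 1: The general case.}\\
Let $M(r)\ceq1+\int_{B_r}\rho^2$, which is finite. We apply Proposition \ref{pro_key} with $Z_k=\partial_k$ and $f=\vp\xi$. By Lemma \ref{lem_cost} and $\rho\le\Lambda^2+\Lambda^{-2}\rho^2$,
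\begin{equation}\label{eq_radii}
\int_{B_r}\Big(|\nabla\nu|^2+\frac{\delta^2\rho^2}{(1+\rho/\Lambda)^\delta}\Big)\le\frac C{(R-r)^2}\Big(\frac{M(R)}{\Lambda^2}+\Lambda^2\Big).
\end{equation}
Let $L\ceq\log(1/\ve)\ge1$, and choose $\Lambda=M(R)^{1/4}$ and $\delta=1/L$. Since $\rho\le1/\ve$, we have $(1+\rho/\Lambda)^\delta\le e^2$. Therefore
\[
M(r)\le\frac{CL^2}{(R-r)^2}M(R)^{1/2}\le\frac12M(R)+\frac{CL^4}{(R-r)^4}.
\]
Lemma \ref{lem_iter} gives $M(3/2)\le CL^4$. We now use \eqref{eq_radii} again, with $r=1$, $R=3/2$, $\Lambda=L$ and $\delta=1$. By \eqref{eq_elem} we obtain $L\int_{B_1}\rho\le CL^2$, which is \eqref{eq_log}.

\emph{Step 2: Rank at least four.}\\
For $x\in\overline{B_2}$ and $\xi\in\R^n$, let $d(x,\xi)$ be the distance of $(\langle\xi,[X_i,X_j](x)\rangle)_{ij}$ from the matrices of rank at most two. The function $d(x,\xi)+|(\langle\xi,X_i(x)\rangle)_i|$ is continuous and positively $1$-homogeneous in $\xi$. By assumption it is positive for $\xi\neq0$, so it is at least $c|\xi|$. On $S$, identity \eqref{eq_skew} with $a,b\le m$ gives $d\le2|\nabla\nu|$. Hence $\rho\le C(1+|\nabla\nu|)$. Then \eqref{eq_radii} with $\Lambda=M(R)^{1/4}$ yields $M(r)\le C(R-r)^{-2}M(R)^{1/2}$, and $M(3/2)\le C$ follows as before.

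\emph{Step 3: Dimension three.}\\
Here $\Sigma=\emptyset$. Let $\theta$ be the contact form with $\theta(X_1)=\theta(X_2)=0$ and $\theta([X_1,X_2])=1$. Let $Z$ be its Reeb field, so that $\theta(Z)=1$ and $\theta([Z,X_i])=0$. The field
\[
V\ceq\vp Z+(X_2\vp)X_1-(X_1\vp)X_2
\]
satisfies $\theta([V,X_i])=0$ for $i=1,2$. Also $[V,\ve\partial_k]=-\sum_j(\partial_kV^j)\,\ve\partial_j$. Hence $[V,Y_a]=A_{ab}Y_b$, where the matrix $A$ does not depend on $\ve$ and $\|A\|_{C^1}\le C(R-r)^{-3}$.

At $t=0$, the vector $(\xi(\Phi_t^*Y_a))_a$ equals the unit vector $\nu$, and its first two derivatives are $A\nu$ and $(VA+A^2)\nu$. By \eqref{eq_flow} for the fields $Y$, the second derivative of the perimeter in \eqref{eq_second} is thus at most $C(R-r)^{-6}\sigma(B_R)$. The second derivative of the volume term is $\int\dv(gV)\,\xi(V)$. Writing $I(r)\ceq\int_{B_r}\rho$, we conclude that
\[
\cQ(\xi(V))\le C(R-r)^{-6}I(R).
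\]
Since $V=Z$ on $\{\psi>0\}$, Proposition \ref{pro_key} applies with $l=1$ and $f=\xi(V)$. It gives
\begin{equation}\label{eq_contact}
\int_{B_r}\frac{\delta^2\rho^2}{(1+\rho/\Lambda)^\delta}\le\frac{C}{(R-r)^6}\big(I(R)+\Lambda^2\big).
\end{equation}
Take $\delta=1$, and let $\Lambda$ be a large multiple of $(R-r)^{-6}$. By \eqref{eq_elem} we get $I(r)\le\frac12I(R)+C(R-r)^{-12}$, so $I(3/2)\le C$. The claim follows from \eqref{eq_contact} with $r=1$, $R=3/2$ and $\Lambda=1$.
\end{proof}

\section{Euclidean regularity of minimizers}\label{sec_main}

We now let $\ve\to0$.

\begin{proof}[Proof of Theorem \ref{teo_main}]
By a covering argument, it suffices to prove \eqref{eq_main} on $B_{1/2}$ when $\overline{B_5}\subset\Omega$. Given $0<|h|<1/3$, let $\ve\ceq|h|^6$ and take $E_\ve$ from Proposition \ref{pro_approx}. By \eqref{eq_log} with $F=E_\ve$,
\[
\int_{B_{1/2}}|\chi_E(x+h)-\chi_E(x)|\,dx\le2|(E\triangle E_\ve)\cap B_1|+|h|\,\hau^{n-1}(\partial^*E_\ve\cap B_1)\le C|h|\log\frac1{|h|}.
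\]

We turn to the last assertion, with the notation of Section \ref{sec_prel}. Fix $0<\delta<1/2$. For small $\tau$ set $a\ceq\tau^\delta\le1/4$ and $U_\tau\ceq\{x\in B_3:a<\chi^\tau(x)<1-a\}$. Let $U_\tau^+$ be the open $\tau$-neighbourhood of $U_\tau$. The function $v\ceq\min\{1,(\chi^\tau-a)_+/(1-2a)\}$ satisfies $|v-\chi|\le2|\chi^\tau-\chi|$. By Lemma \ref{lem_moll},
\[
\int\eta\,d|X\chi|\le\frac1{1-2a}\int_{U_\tau}\eta|X\chi^\tau|\,dx+C\tau^{1/2}\le\int_{U_\tau^+}\eta\,d|X\chi|+C\tau^\delta .
\]
Hence $P_X(E,B_2\setminus U^+_\tau)\le C\tau^\delta$. Therefore, in $B_2$, the perimeter is concentrated on the set $T_\delta\ceq\bigcap_k\bigcup_{j\ge k}U^+_{2^{-j}}$.

For $x\in U_\tau$, the integral of $|\chi(y)-\chi(z)|$ over $B(x,\tau)\times B(x,\tau)$ is at least $ca\tau^{2n}$. By \eqref{eq_main}, the sum of these integrals over a family of disjoint balls is at most $C\tau^{n+1}\log(1/\tau)$. So $U_\tau^+$ can be covered by $C\tau^{1-n-\delta}\log(1/\tau)$ balls of radius $3\tau$, and $T_\delta$ has dimension at most $n-1+\delta$. We conclude by intersecting the sets $T_\delta$ along a sequence $\delta\to0$.
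\end{proof}

Isoperimetric sets require a global approximation. A Carnot group of step two can be written as $\R^n=\R^m_x\times\R^l_t$ with
\[
X_i=\partial_{x_i}+\sum_{k=1}^l(M_kx)_i\,\partial_{t_k},
\]
where the matrices $M_k$ are skew-symmetric and linearly independent; here $Q=m+2l$. An \emph{isoperimetric set} is a minimizer of $P_X(F)/|F|^{1-1/Q}$ among sets with $0<|F|<\infty$. Such sets exist and are bounded up to negligible sets \cite{lr}. After an intrinsic dilation, we may assume that our set is compactly contained in the interior of a closed coordinate cube $K_0\subset B_1$.

\begin{lem}\label{lem_iso}
Let $E$ be an isoperimetric set as above. There are $\ve_j\to0$ and minimizers $F_j\subset K_0$ of functionals of the form \eqref{eq_funct}, with $\ve=\ve_j$, such that
\[
|F_j\triangle E|\to0,\qquad P_Y(F_j)\to P_X(E),\qquad\int\rho^{2-\delta}\,d\sigma\le C\delta^{-2}\quad\text{for }0<\delta\le1 .
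\]
Here $\rho$ and $\sigma$ are those of $F_j$, and $C$ does not depend on $j$.
\end{lem}

\begin{proof}
\emph{Step 1: Construction.}\\
Let $v_0\ceq|E|$ and $H_0\ceq(1-1/Q)P_X(E)/v_0$. For $\beta$ large enough,
\[
P_X(E)(v/v_0)^{1-1/Q}\ge P_X(E)+H_0(v-v_0)-\beta(v-v_0)^2\qquad\text{for all }v\ge0 .
\]
Hence $E$ minimizes
\begin{equation}\label{eq_isof}
P_X(F)-H_0|F|+\beta(|F|-v_0)^2
\end{equation}
among bounded sets. Choose a smooth function $\bar g\ge-H_0$, equal to $-H_0$ on $E$ and to $2\beta v_0+1$ outside $K_0$. Then $E$ also minimizes $\cF(F)\ceq P_X(F)+\int_F\bar g\,dx+\beta(|F|-v_0)^2$. For $0<\tau<1/3$ let
\[
\cG(F)\ceq P_Y(F)+\int_F\bar g\,dx+\beta(|F|-v_0)^2+\tau\int(1-2\chi_E*\phi_\tau)(\chi_F-\chi_E)\,dx .
\]

We claim that $\cG(F\cap K_0)\le\cG(F)$ for every bounded $F$. If $\ell$ is a coordinate function, the field $|Y\ell|^{-1}(Y_a\ell)Y_a$ is divergence free. This is clear for $\ell=x_i$. For $\ell=t_k$, its divergence is
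\[
\dv_x\frac{M_kx}{\sqrt{|M_kx|^2+\ve^2}},
\]
which vanishes by skew-symmetry. By the divergence theorem, intersecting $F$ with a coordinate half-space therefore does not increase $P_Y$. Moreover, removing a volume $\mu$ outside $K_0$ lowers the two integrals by at least $2\beta v_0\mu$ in total, and raises the quadratic term by at most $2\beta v_0\mu$. This proves the claim. So a minimizer $F_\tau$ of $\cG$ among subsets of $K_0$ is a minimizer among all bounded sets.

By mollification and the coarea formula, $E$ can be approximated in measure and in $X$-perimeter by bounded smooth sets. For each such set, $P_Y\to P_X$ as $\ve\to0$. We can thus choose $\ve\le\tau$ so that $\cG(F_\tau)\le\cF(E)+\tau^2$. On the other hand,
\[
\cG(F_\tau)\ge\cF(E)+\tau|F_\tau\triangle E|-2\tau\|\chi_E*\phi_\tau-\chi_E\|_{L^1}.
\]
Hence $|F_\tau\triangle E|\to0$ as $\tau\to0$. The upper bound on $\cG(F_\tau)$ and lower semicontinuity then give $P_Y(F_\tau)\to P_X(E)$.

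\emph{Step 2: The estimate.}\\
Section \ref{sec_est} applies to $F_\tau$ with constants independent of $\tau$. Take $Z_k\ceq\partial_{t_k}$. These fields commute with every $Y_a$, and $\dv Y_a=0$. So \eqref{eq_jac} gives $\cL\alpha_k=-Z_kg$. Since $S\subset K_0$, we may use Proposition \ref{pro_key} with $\psi=1$ on $B_1$ and $f=\alpha$. Let $I\ceq\int\rho\,d\sigma$. By \eqref{eq_ground} and \eqref{eq_stab},
\[
\sum_k\cQ(\alpha_k)\le CI,\qquad-\cQ(\zeta)\le C(I+\Lambda)^2 .
\]
Thus \eqref{eq_key} gives
\[
\int\frac{\delta^2\rho^2}{(1+\rho/\Lambda)^\delta}\,d\sigma\le C\Big(\frac{I^2}{\Lambda^2}+I+\Lambda^2\Big).
\]
Take $\delta=1$ and $\Lambda=\sqrt{1+I}$. By \eqref{eq_elem} we get $I\le C\sqrt{1+I}$, so $I\le C$. Taking $\Lambda=1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo_bv}]
Let $p\ceq1+\gamma$, and let $p'$ be the conjugate exponent. In cases (a) and (b) we use Proposition \ref{pro_approx} and Theorem \ref{teo_unif}; in case (c) we use Lemma \ref{lem_iso}. In each case we obtain sets $F_j$ converging to $E$ in measure in $B_1$. Their measures $\sigma_j$ converge weakly to $P_X(E,\cdot)$ in $B_1$, and $\int_{B_1}\rho^p\,d\sigma_j\le C$.

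For $V\in C^\infty_c(B_1,\R^n)$, H\"older's inequality gives
\[
\Big|\int_E\dv V\,dx\Big|=\lim_j\Big|\int\xi(V)\,d\sigma_j\Big|\le C\lim_j\|V\|_{L^{p'}(\sigma_j)}=C\|V\|_{L^{p'}(P_X(E,\cdot))}.
\]
Hence, in $B_1$, we have $D\chi_E=w\,P_X(E,\cdot)$ for some $w\in L^p(P_X(E,\cdot))$. In particular $E$ has finite Euclidean perimeter in $B_1$. Since $P_X(E,\cdot)=|N_X|\,|D\chi_E|$, we have $|w|\,|N_X|=1$ at $\hau^{n-1}$-a.e.\ point of $\partial^*E\cap B_1$. Thus the characteristic set is negligible, and
\[
\int_{\partial^*E\cap B_1}|N_X|^{-\gamma}\,d\hau^{n-1}=\int_{B_1}|w|^p\,dP_X(E,\cdot)<\infty .
\]

Finally, the integrand in \eqref{eq_flow} is Lipschitz in $t$, uniformly on $\partial^*E\cap A$. It is differentiable at $t=0$ wherever $N_X\ne0$, hence $\hau^{n-1}$-almost everywhere. We may therefore differentiate under the integral sign, and \eqref{eq_first} follows from the minimality of $E$. In case (c) we use that $E$ minimizes \eqref{eq_isof}.
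\end{proof}

\section{Failure of the estimate in step three}\label{sec_engel}

Bellettini and Le Donne \cite{bld} found a set with constant horizontal normal, hence a perimeter minimizer, whose Euclidean perimeter is not locally finite. Their example lives in the free Carnot group of rank two and step three. Sets whose normal is constant only locally show that \eqref{eq_main} fails by a power already in the Engel group. This is $\R^4$ with
\[
X_1=\partial_1,\qquad X_2=\partial_2+x_1\partial_3+\tfrac12x_1^2\partial_4 .
\]

\begin{pro}\label{pro_engel}
Let $\Omega\ceq\{|x_2|<1\}$ and $K\ceq[-\frac12,\frac12]^4$. There is $c_0>0$ with the following property. For every small $h>0$ there is a perimeter minimizer $E$ in $\Omega$, with smooth boundary, such that
\[
\int_K|\chi_E(x+he_4)-\chi_E(x)|\,dx\ge c_0h^{1/2}.
\]
\end{pro}

\begin{proof}
Let $\Pi(x)\ceq(x_1,\,x_3-x_1x_2,\,x_4-\frac12x_1^2x_2)$. On $\R^3$, with coordinates $(a,b,c)$, consider the fields $A\ceq\partial_a$ and $B\ceq\partial_b+a\partial_c$. Every smooth function $w$ satisfies
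\[
X_2(w\circ\Pi)=0,\qquad X_1(w\circ\Pi)=(Aw)\circ\Pi-x_2\,(Bw)\circ\Pi .
\]
Take a nonzero $\theta\in C^\infty_c(-\frac12,\frac12)$ and set $f(a,b,c)\ceq\sum_{j\in\mathbb Z}\theta(a-j)\sin(c-jb)$. Then $Bf=\sum_j(a-j)\theta(a-j)\cos(c-jb)$. So $|Af|+|Bf|\le1/2$ if $\theta$ is small in $C^1$.

Let $\tau\ceq\sqrt{h/\pi}$, and define
\[
w(a,b,c)\ceq a+\tau f(a/\tau,b/\tau,c/\tau^2),\qquad u\ceq w\circ\Pi .
\]
In $\Omega$ we have $X_2u=0$ and $X_1u\ge1/2$. Hence every set $\{u<s\}$ is smooth and is calibrated by the divergence free field $X_1$. It is therefore a perimeter minimizer in $\Omega$.

Since $f(a,b,c+\pi)=-f(a,b,c)$, we have $|u(x+he_4)-u(x)|=2|u(x)-x_1|$. Integrating first in $x_4$ and then in $x_1$, we see that the integral of this function over $K$ is at least a constant multiple of $\tau$. The function $u$ is bounded on $K\cup(K+he_4)$, uniformly in $h$. By the layer cake formula, some set $E=\{u<s\}$ has the required property.
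\end{proof}

\begin{thebibliography}{99}

\bibitem{amb02} L. Ambrosio, Fine properties of sets of finite perimeter in doubling metric measure spaces, \emph{Set-Valued Anal.} 10 (2002).

\bibitem{bg} F. Baudoin and N. Garofalo, Curvature-dimension inequalities and Ricci lower bounds for sub-Riemannian manifolds with transverse symmetries, \emph{J. Eur. Math. Soc.} 19 (2017).

\bibitem{bld} C. Bellettini and E. Le Donne, Sets with constant normal in Carnot groups: properties and examples, \emph{Comment. Math. Helv.} 96 (2021).

\bibitem{ccm09} L. Capogna, G. Citti and M. Manfredini, Regularity of non-characteristic minimal graphs in the Heisenberg group $\mathbb H^1$, \emph{Indiana Univ. Math. J.} 58 (2009).

\bibitem{ccm10} L. Capogna, G. Citti and M. Manfredini, Smoothness of Lipschitz minimal intrinsic graphs in Heisenberg groups $\mathbb H^n$, $n>1$, \emph{J. Reine Angew. Math.} 648 (2010).

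\bibitem{ckl} W.-C. Chen, W.-T. Kao and C.-K. Lien, The isoperimetric inequality in higher-dimensional Heisenberg groups, arXiv:2610.03905.

\bibitem{chy09} J.-H. Cheng, J.-F. Hwang and P. Yang, Regularity of $C^1$ smooth surfaces with prescribed $p$-mean curvature in the Heisenberg group, \emph{Math. Ann.} 344 (2009).

\bibitem{cl} M. Cicalese and G. P. Leonardi, A selection principle for the sharp quantitative isoperimetric inequality, \emph{Arch. Ration. Mech. Anal.} 206 (2012).

\bibitem{dgn} D. Danielli, N. Garofalo and D.-M. Nhieu, Sub-Riemannian calculus on hypersurfaces in Carnot groups, \emph{Adv. Math.} 215 (2007).

\bibitem{dm} M. Di Marco, Whitney extension theorem and intrinsic rectifiability of jump sets in Carnot-Carath\'eodory spaces, arXiv:2609.10471.

\bibitem{fssc96} B. Franchi, R. Serapioni and F. Serra Cassano, Meyers-Serrin type theorems and relaxation of variational integrals depending on vector fields, \emph{Houston J. Math.} 22 (1996).

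\bibitem{fssc01} B. Franchi, R. Serapioni and F. Serra Cassano, Rectifiability and perimeter in the Heisenberg group, \emph{Math. Ann.} 321 (2001).

\bibitem{fssc03} B. Franchi, R. Serapioni and F. Serra Cassano, On the structure of finite perimeter sets in step 2 Carnot groups, \emph{J. Geom. Anal.} 13 (2003).

\bibitem{gn96} N. Garofalo and D.-M. Nhieu, Isoperimetric and Sobolev inequalities for Carnot-Carath\'eodory spaces and the existence of minimal surfaces, \emph{Comm. Pure Appl. Math.} 49 (1996).

\bibitem{giusti} E. Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem{hrr} A. Hurtado, M. Ritor\'e and C. Rosales, The classification of complete stable area-stationary surfaces in the Heisenberg group $\mathbb H^1$, \emph{Adv. Math.} 224 (2010).

\bibitem{jerison} D. Jerison, The Poincar\'e inequality for vector fields satisfying H\"ormander's condition, \emph{Duke Math. J.} 53 (1986).

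\bibitem{ksc} B. Kirchheim and F. Serra Cassano, Rectifiability and parameterization of intrinsic regular surfaces in the Heisenberg group, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 3 (2004).

\bibitem{lnpv} E. Le Donne, L. Nalon, N. Paddeu and S. Verzellesi, Hypergenerated Carnot groups, preprint (2025).

\bibitem{lr} G. P. Leonardi and S. Rigot, Isoperimetric sets on Carnot groups, \emph{Houston J. Math.} 29 (2003).

\bibitem{maggi} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem{monti14} R. Monti, Lipschitz approximation of $\mathbb H$-perimeter minimizing boundaries, \emph{Calc. Var. Partial Differential Equations} 50 (2014).

\bibitem{montinotes} R. Monti, Isoperimetric problem and minimal surfaces in the Heisenberg group, in \emph{Geometric measure theory and real analysis}, Edizioni della Normale, 2014.

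\bibitem{mv} R. Monti and D. Vittone, Height estimate and slicing formulas in the Heisenberg group, \emph{Anal. PDE} 8 (2015).

\bibitem{morgan} F. Morgan, Regularity of isoperimetric hypersurfaces in Riemannian manifolds, \emph{Trans. Amer. Math. Soc.} 355 (2003).

\bibitem{nsw} A. Nagel, E. M. Stein and S. Wainger, Balls and metrics defined by vector fields I: basic properties, \emph{Acta Math.} 155 (1985).

\bibitem{ssy} R. Schoen, L. Simon and S.-T. Yau, Curvature estimates for minimal hypersurfaces, \emph{Acta Math.} 134 (1975).

\bibitem{scv} F. Serra Cassano and D. Vittone, Graphs of bounded variation, existence and local boundedness of non-parametric minimal surfaces in Heisenberg groups, \emph{Adv. Calc. Var.} 7 (2014).

\bibitem{verz} S. Verzellesi, Blow-ups and rectifiability of sets of finite perimeter in Carnot groups, arXiv:2612.39469.

\end{thebibliography}

\end{document}
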